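\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbf C}\def\R{\mathbf R}\def\Z{\mathbf Z}\def\P{\mathbb P}
\def\Aut{\mathsf{Aut}}\def\GL{\mathsf{GL}}\def\SL{\mathsf{SL}}
\def\SO{\mathsf{SO}}\def\SU{\mathsf{SU}}\def\Sp{\mathsf{Sp}}\def\F{\mathsf F}
\def\Nef{\mathrm{Nef}}\def\nd{\mathrm{nd}}\def\exc{\mathrm{exc}}
\def\Sym{\mathrm{Sym}}\def\mult{\mathrm{mult}}\def\ord{\mathrm{ord}}
\def\Ka{\mathcal K}\def\V{\mathcal V}\def\J{\mathcal J}

\begin{document}

\title[Higher rank groups of automorphisms]{Minimal actions of higher rank groups on projective manifolds, and Zimmer's program for Kazhdan groups}
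\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ act on a complex projective manifold of any dimension. Assume that the Zariski closure of its action on divisor classes has higher rank; $\Gamma$ need not be a lattice. We prove that the minimal invariant subvarieties are bundles of flag manifolds over \'etale quotients of abelian varieties. This gives the sharp Zimmer bound, on projective manifolds, for every Kazhdan group that has virtually no Zariski dense morphism to $\Sp(1,m)$ or $\F_4^{-20}$.

\medskip
\noindent{\sc R\'esum\'e.} Nous d\'ecrivons, en toute dimension, les sous-vari\'et\'es invariantes minimales d'un groupe d'automorphismes dont l'adh\'erence de Zariski est de rang sup\'erieur. Nous en d\'eduisons une borne de Zimmer optimale pour une large classe de groupes de Kazhdan.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

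\section{Introduction}

\subsection{Zimmer's program without lattices}
Cantat and Zeghib raise two problems in \cite{CZ1}. One is to classify the holomorphic actions of higher rank lattices, along the lines of Zimmer's program. The other is to understand the group of connected components of $\Aut(X)$, for a compact complex manifold $X$. They solve the first problem for K\"ahler threefolds, using Margulis superrigidity.

Superrigidity is of little help for the second problem. An automorphism group has no reason to be a lattice in the Zariski closure of its action on cohomology: it may be thin, or free. We show that the Zariski closure alone forces rigidity. Our statements hold in every dimension and assume no invariant measure.

\subsection{Examples: flag manifolds, tori, and K3 surfaces}
Manifolds are connected. An action on a projective variety is {\bf minimal} if it preserves no non-empty proper Zariski closed subset. On an irreducible variety, minimality passes to subgroups of finite index. Every action has minimal invariant closed subsets, by noetherianity.

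\begin{eg}
A {\bf flag manifold} is a projective manifold $F$ on which a linear algebraic group acts transitively. Any Zariski dense subgroup of $\Aut(F)$ acts minimally.
\end{eg}

\begin{eg}
Let $p$ be a point of infinite order on an elliptic curve $E$, and $n\geq3$. The Kazhdan group $\SL_n(\Z)\ltimes\Z^n$ acts minimally on $E^n$, with $\Z^n$ translating by the points of $(\Z p)^n$. One can replace $\SL_n(\Z)$ by any Zariski dense subgroup.
\end{eg}

\begin{eg}\label{eg:K3}
The automorphism group of a very general K3 surface of degree $(2,2,2)$ in $(\P^1)^3$ acts minimally \cite{CD}. Its Zariski closure on divisor classes is locally isomorphic to $\SO(1,2)$.
\end{eg}

\subsection{Groups of higher rank}
Let $N=N^1(X)$ be the real N\'eron--Severi space of a projective manifold $X$.

\begin{defi}
A real linear algebraic group has {\bf higher rank} if every algebraic quotient of its identity component that has real rank at most $1$ is compact. An action $\Gamma\to\Aut(X)$ has {\bf higher rank} if the Zariski closure of the image of $\Gamma$ in $\GL(N)$ does.
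\end{defi}

Thus a semi-simple group has higher rank when it has no factor of rank one. Compact groups are allowed, and so are groups such as $\SL_3(\R)\ltimes\R^3$.

\subsection{Main results}

\begin{thmA}
Let $\Gamma\to\Aut(X)$ be an action of higher rank on a complex projective manifold. Let $Z$ be an irreducible component of a minimal non-empty invariant Zariski closed subset. Then $Z$ is smooth, and there is a locally trivial fibration $Z\to B$, equivariant under a finite index subgroup of $\Gamma$, such that
\begin{itemize}
\item the fiber is a flag manifold;
\item the base $B$ has a finite \'etale cover by an abelian variety.
\end{itemize}
\end{thmA}

The fiber and the base may be points. In particular, a simply connected manifold with a minimal action of higher rank is a flag manifold. Example \ref{eg:K3} shows that the hypothesis on the rank cannot be dropped.

\begin{thmB}
Let $\Gamma$ be a discrete group with Kazhdan's property {\rm (T)}. Assume that no finite index subgroup of $\Gamma$ has a Zariski dense morphism to the adjoint group of $\Sp(1,m)$, $m\geq2$, or of $\F_4^{-20}$. Then Theorem A applies to all actions of $\Gamma$ on projective manifolds. If $\Gamma$ acts with infinite image on a projective manifold of dimension $n$, then a finite index subgroup of $\Gamma$ acts with infinite image on a flag manifold of dimension at most $n$.
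\end{thmB}

So the least dimension in which such a group virtually acts is determined by its linear representations. This is what Zimmer's conjecture predicts for lattices.

\begin{rem}
We use the following recent theorem once, in \S\ref{par:base}.

\smallskip
\noindent{\bf Nonvanishing} (\cite{OA}; see also \cite{Survey}). {\it If the canonical class of a complex projective manifold $B$ is nef, then $H^0(B,mK_B)\neq0$ for some $m>0$.}
\smallskip

\noindent Sections 2 to 5 do not depend on it. Section \ref{sec:compl} lists the cases that we leave open.
\end{rem}

\subsection{Organization of the paper}
Let $\Gamma$ act minimally on $X$, and let $G$ be its Zariski closure.

\smallskip\noindent(1) The nef cone need not be $G$-invariant. However, it lies in a $G$-invariant convex cone on which the Hodge index theorem holds. Section \ref{sec:hodge} deduces that three general translates of a suitable nef class are numerically independent.

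\smallskip\noindent(2) Section \ref{sec:sub} studies how the numerical dimension of a nef class varies on subvarieties.

\smallskip\noindent(3) Section \ref{sec:rays} shows that the $K_X$-negative extremal rays have finite orbits. The locus of a ray with infinite orbit would have codimension at least twice the dimension of its fibers, which deformation theory forbids.

\smallskip\noindent(4) Section \ref{sec:CY} excludes Calabi--Yau and hyperk\"ahler manifolds, by showing that their second Chern class would vanish.

\smallskip\noindent(5) Section \ref{sec:proofs} proves Theorems A and B.

\subsection{Notes and references}
For lattices acting on K\"ahler manifolds, see \cite{Ca,CZ1,CZ2}; these papers bound the rank and classify the actions of dimension at most the rank plus one. Birational actions of arithmetic groups are treated in \cite{CX}. For smooth and analytic actions, see \cite{BFH}, and \cite{RHW,LM} in the measure preserving case. General Kazhdan groups are considered in \cite[\S3]{CZ1}, which describes their actions on surfaces and their invariant curves and surfaces in threefolds. Theorem A is a higher rank counterpart of the conjecture of Reichstein, Rogalski and Zhang on minimal actions of $\Z$ (see \cite{RRZ,OZ}).

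Several ideas are borrowed. The convex cone in (1) is due to Kashiwara and Kawai \cite{KK}, and Lemma \ref{lem:hodge} adapts an argument of Dinh and Sibony \cite{DS}. Lesieutre \cite{Le} studied extremal rays with infinite orbit on threefolds. The count of sections along the diagonal in \S\ref{par:diag} is a classical device, used for instance in \cite{CPa}. The analysis of base loci in \S\ref{par:loci} follows the scheme of H\"oring and Peternell \cite{HP}.

\section{Automorphisms, algebraic groups, and Hodge theory}\label{sec:hodge}

Throughout, $X$ is a projective manifold of dimension $n$, $\Nef\subset N$ is its nef cone, and $H$ is a very ample class. Subvarieties are irreducible.

\subsection{Actions of higher rank}\label{par:groups}

\begin{lem}\label{lem:inherit}
Higher rank passes to invariant submanifolds, to equivariant surjective images, and to the group of lifts to a finite \'etale cover.
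\end{lem}

\begin{proof}
Higher rank is preserved by quotients and by extensions with compact kernel. The Zariski closure of $\Gamma$ in $\GL(H^*(X,\R))$ preserves the cup product and the Hodge decomposition. The stabilizer of an ample class in it is therefore compact, since it preserves the Hodge scalar product. So higher rank can be tested on any invariant subspace of $N$ that contains an ample class. For a submanifold or a cover, test it on the image of $N^1(X)$. For a surjection $X\to Y$, note that $N^1(Y)$ embeds in $N^1(X)$.
\end{proof}

\begin{lem}\label{lem:T}
All actions of a group $\Gamma$ as in Theorem B have higher rank.
\end{lem}

\begin{proof}
Let $Q$ be a non-compact quotient of real rank at most $1$. A finite index subgroup of $\Gamma$ has Zariski dense image in $Q$, and this image is not relatively compact. Kazhdan groups have relatively compact image in amenable Lie groups and in groups locally isomorphic to $\SO(1,m)$ or $\SU(1,m)$ (see \cite{BHV}). Hence $Q$ has an adjoint simple quotient of rank one, which is of type $\Sp(1,m)$ or $\F_4^{-20}$. This is excluded.
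\end{proof}

From now on, the action has higher rank. Let $G$ be the identity component, as a Lie group, of the Zariski closure of $\Gamma$ in $\GL(N)$. Passing to a finite index subgroup, we assume that $\Gamma$ maps into $G$. Let $A\subset G$ be the identity component of a maximal split torus. A Levi factor of $G$ has compact center and no simple factor of rank one. Thus:
\begin{itemize}
\item a representation of $G$ is bounded if and only if $A$ acts trivially;
\item every non-zero weight of $A$ has at least three conjugates under the Weyl group.
\end{itemize}

Assume that $G$ is not compact. The limit cone of a Zariski dense subgroup of a semi-simple group has non-empty interior \cite{Ben}. After conjugating $A$, we can therefore fix $\gamma\in\Gamma$ whose hyperbolic part lies in $A$ and separates the weights of $N$. Let $N'$ be an unbounded subquotient of $N$ or $N^*$. Write $N'=N^+\oplus N^-$, where $N^+$ is the weight space that $\gamma$ expands most and $N^-$ is the sum of the others. The weight of $N^+$ is not zero. The iterates $\gamma^m$ push every compact subset of $\P(N')\setminus\P(N^-)$ uniformly towards $\P(N^+)$.

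\begin{lem}\label{lem:limit}
Let $N'$ be an unbounded quotient of $N$. Let $\mathcal C\subset N'$ be a closed $\Gamma$-invariant convex cone that has non-empty interior and contains no line. There are an eigenvector $v\in\mathcal C$ of $A$, of non-zero weight, and a compact set $\Lambda\subset\P(\mathcal C)$ with the following property: every non-empty open subset of $\Lambda$ is Zariski dense in the Zariski closure $\V$ of $G[v]$.
\end{lem}

\begin{proof}
Iterating an interior point shows that $\mathcal C\cap N^+\neq0$. The condition $gN^+\cap N^-=0$ defines a Zariski neighborhood of $1$ in $G$. Choose $g_0=1,g_1,\dots,g_l\in\Gamma$ in this neighborhood that generate a Zariski dense subgroup. Let $\mathcal O$ be a compact neighborhood of $\P(\mathcal C\cap N^+)$ in $\P(\mathcal C)$ such that no $g_i\mathcal O$ meets $\P(N^-)$. For large $m$, the elements $\gamma^mg_i$ map $\mathcal O$ into itself. They generate a Zariski dense semigroup $\Sigma$.

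Let $\Lambda\subset\mathcal O$ be a minimal non-empty compact $\Sigma$-invariant set. As $\gamma^m\in\Sigma$, it contains a point $[v]\in\P(N^+)$, and it is the closure of $\Sigma[v]$. If $O\subset\Lambda$ is open and non-empty, finitely many sets $\sigma^{-1}O$, $\sigma\in\Sigma$, cover $\Lambda$. Since $\V$ is irreducible and $G$-invariant, $O$ is Zariski dense in $\V$.
\end{proof}

\subsection{Forms and numerical dimension}
A {\bf form} of dimension $r$ is a symmetric $r$-linear form $\Theta$ on $N$. Cycles of dimension $r$ give examples. We write $\Theta y$ for the contraction with $y\in N$; it is zero if $r=0$. We set
$$P_\Theta(x)=\Theta x^r,\qquad \nd_\Theta(y)=\max\{p\,;\ \Theta y^p\neq0\}.$$
Thus $\nd_\Theta(y)$ is the degree of the polynomial $P_\Theta$ in the direction $y$. A form is {\bf positive} if it is non-negative on products of nef classes. A subspace $T$ {\bf kills} $\Theta$ if $\Theta t=0$ for all $t\in T$.

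Let $\Theta$ be non-negative on a convex cone with non-empty interior. We use two elementary facts freely. If $\Theta\neq0$, it is strictly positive on products of interior classes. If a sum of classes of the cone kills $\Theta$, so does each term.

\subsection{The Hodge--Riemann cone}
Consider the classes of $N$ that satisfy the hard Lefschetz theorem on $H^*(X,\R)$. They form an open set. Let $\Ka$ be the connected component that contains the ample cone.

\begin{thm}[Kashiwara--Kawai {\cite[Prop.~1.2.2]{KK}}, Cattani {\cite[\S4]{Cat}}]\label{thm:KK}
The cone $\Ka$ is convex, and the mixed Hodge--Riemann relations hold on it. In particular, for $x_i\in\Ka$, we have $x_1\cdots x_n>0$, and the quadratic form $x\mapsto x_1\cdots x_{n-2}\,x^2$ has exactly one positive direction.
\end{thm}

Every element of $G$ extends to an automorphism of the cohomology ring, and $G$ is connected. Hence {\sl $G$ preserves $\Ka$}.

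For a $G$-invariant subspace $T\subset N$, put
$$\Nef_T=\overline{\Nef+T}\ \subset\ \Ka_T=\overline{\Ka+T}.$$
We call a non-zero form $\Theta$ a {\bf $T$-section} if it is killed by $T$, spans a $G$-invariant line, and is a limit of intersections of ample classes. For example, $X$ is a $0$-section. By continuity, a $T$-section is non-negative on $\Ka_T$, and its two-dimensional contractions with classes of $\Ka_T$ have at most one positive direction.

\begin{lem}\label{lem:hodge}
Let $\Theta$ be a $T$-section, and let $\Xi$ be its product with some classes of $\Ka_T$.
\begin{enumerate}
\item If $x,y\in\Ka_T$ and $\Xi xy=0$, then $\Xi x$ and $\Xi y$ are collinear.
\item Let $V\subset N/T$ be a $G$-invariant subspace with a basis made of classes of $\Ka_T$. Let $y$ be the sum of this basis and $p=\nd_\Theta(y)$. Then $\Theta y^p$ spans a $G$-invariant line.
\item Let $v_i\in\Ka_T$ be eigenvectors of $A$ modulo $T$, with distinct weights, and let $k_i=\nd_\Theta(v_i)$. Then $\Theta\prod v_i^{k_i}\neq0$.
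\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $\Xi x$ and $\Xi y$ are non-zero and that $r=\dim\Xi\geq2$. Take $b_1,\dots,b_{r-1}\in\Ka$ and put $q=\Xi b_1\cdots b_{r-2}$. Choose $c$ with $q(x-cy,b_{r-1})=0$. Since $q(x,y)=0$, we have $q(x-cy,x-cy)\geq0$. As $q$ has a single positive direction, $x-cy$ is in its kernel. So the ratio
$$\Xi xb_1\cdots b_{r-1}\,/\,\Xi yb_1\cdots b_{r-1}$$
does not depend on $b_{r-1}$. By symmetry, it is constant.

(2) All products of $p+1$ classes of $V$ kill $\Theta$. Let $x_1,\dots,x_p$ lie in the open cone generated by the basis. Then $\Theta x_1\cdots x_p\neq0$, and by (1) the line it spans does not change when one $x_i$ is changed. This line is therefore $\Theta\,\Sym^p(V)$, which is invariant.

(3) Otherwise, take a minimal vanishing monomial $\Theta\prod v_i^{a_i}$ with $a_i\leq k_i$. It involves two indices $i\neq j$; write it as $\Xi v_iv_j$. Then $\Xi v_i$ and $\Xi v_j$ are non-zero eigenvectors of $A$ with distinct weights. This contradicts (1).
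\end{proof}

\begin{cor}\label{cor:three}
Let $\Theta$ be a $T$-section. Let $v\in\Ka_T$ be an eigenvector of $A$ modulo $T$, of non-zero weight, and let $k=\nd_\Theta(v)$. For $(g_1,g_2,g_3)$ in a non-empty Zariski open subset of $G^3$,
$$\nd_\Theta(g_1v+g_2v+g_3v)=3k.$$
\end{cor}

\begin{proof}
All translates of $v$ lie in $\Ka_T$ and have numerical dimension $k$. The equality therefore amounts to the open condition $\Theta\prod(g_iv)^k\neq0$. By Lemma \ref{lem:hodge}(3), it holds for three Weyl conjugates of $v$ with distinct weights.
\end{proof}

\section{Subvarieties and numerical dimension}\label{sec:sub}

This section involves no group.

\subsection{Siu's inequality}
If $a$ and $b$ are nef on a variety of dimension $r$ and $a^r>ra^{r-1}b$, then $a-b$ is big \cite[Thm.~2.2.15]{La}. We need a version for complete intersections.

\begin{lem}\label{lem:siu}
Let $W\subset X$ be a subvariety of dimension $j+r$, with $r\geq1$. Let $h_1,\dots,h_j,a,b$ be rational ample classes such that
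$$W h_1\cdots h_j\,(a^r-ra^{r-1}b)>0 .$$
There is a proper closed subset $D\subset W$ such that the form $Zh_1\cdots h_j(a-b)$ is positive for every subvariety $Z\subset W$ with $Z\not\subset D$ and $\dim Z>j$.
\end{lem}

\begin{proof}
We may assume that the $h_i$ are very ample. Let $\mathcal W\subset W\times\prod|h_i|$ be the incidence variety; it is a bundle of products of projective spaces over $W$. The class $a-b$ is big on the generic fiber of $\mathcal W\to\prod|h_i|$. So a multiple of $a-b$, twisted by a line bundle from $\prod|h_i|$, has a non-zero section $s$ on $\mathcal W$. Let $D$ be the set of points of $W$ over which $s$ vanishes identically.

If $Z\not\subset D$, then $s$ is non-zero on the preimage of $Z$, which is irreducible. Hence $s$ vanishes on no component of a general intersection of $Z$ with members of the $|h_i|$. Thus $Zh_1\cdots h_j(a-b)$ is a non-negative multiple of an effective cycle.
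\end{proof}

\subsection{Excess}
Fix a nef class $\eta\in N$. The {\bf excess} of a subvariety $Z$ is
$$\exc(Z)=\dim Z-\nd_Z(\eta).$$
When $\eta$ is the pull-back of an ample class by a morphism, this is the dimension of the general fiber of the morphism restricted to $Z$.

\begin{lem}\label{lem:excess}
The subvarieties $Z\subset W$ with $\exc(Z)>\exc(W)$ lie in a proper closed subset of $W$. Consequently, in any closed subset of $X$, the union of the subvarieties of excess at least $c$ is closed, and its components have excess at least $c$.
\end{lem}

\begin{proof}
Put $j=\exc(W)$; we may assume $j<\dim W$. Apply Lemma \ref{lem:siu} with $h_i=H$, with $b=\epsilon H$ for a small $\epsilon$, and with $a$ so close to $\eta$ that $\beta=\eta-a+b$ is ample. If $Z\not\subset D$ and $\dim Z>j$, then $ZH^j(\eta-\beta)$ is positive. So
$$ZH^j\eta^{\dim Z-j}\geq ZH^j\beta^{\dim Z-j}>0,$$
and $\exc(Z)\leq j$. For the second assertion, apply the first to the components of the closure of the union.
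\end{proof}

\subsection{Transversals}
If a morphism is equidimensional, it is finite on a general complete intersection of high degree. The same holds for nef classes.

\begin{pro}\label{pro:transversal}
Let $0\leq c<n$. Assume that every subvariety of $X$ has excess at most $c$. Then $\eta$ is ample on some smooth complete intersection $Y$ of $c$ hypersurfaces whose classes are multiples of $H$. One can choose $Y$ so that it is contained in no member of a given countable family of proper closed subsets of $X$.
\end{pro}

\begin{proof}
For $c=0$, this is the Nakai--Moishezon criterion for real classes \cite{CP}. Let $c\geq1$. Call a subvariety $Z$ {\sl bad} if $\exc(Z)\geq c$, that is, if
$$\dim Z\geq c\quad\text{and}\quad Z\,\eta^{\dim Z-c+1}H^{c-1}=0 .$$
By induction, it suffices to find a multiple $L$ of $H$ such that a very general $Y\in|L|$ contains no bad subvariety.

Badness is a numerical condition, and all components of a limit of bad subvarieties are bad. The Chow variety of $X$ has countably many components, each of them projective. So, for each $d$, either every $Y\in|L|$ contains a bad subvariety of dimension $d$, or a very general one contains none. Let $\beta(L)$ be the largest $d$ of the first kind, or $-\infty$. Assume that $\beta=\beta(L)\neq-\infty$, so that $\beta\geq1$. We prove that $\beta(2L)<\beta$, which is enough.

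By Lemma \ref{lem:excess}, a very general $Y\in|L|$ contains finitely many bad subvarieties of dimension $\beta$. Let $B(Y)$ be their union. There is a closed subset $\mathcal B$ of the incidence variety $\mathcal I=\{(x,Y)\,;\,x\in Y\}$ whose very general fiber over $|L|$ is $B(Y)$.

Suppose that $\beta(2L)\geq\beta$. Take very general members $Y'=\{y'=0\}$ and $Y''=\{y''=0\}$ of $|L|$, and a general section $g$ of $2L$. Each member of the pencil $y'y''=tg$ contains a bad subvariety of dimension $\beta(2L)$. After a finite base change, we get an irreducible family $\mathcal Z$ of such subvarieties over a curve. Let $Z_1$ be a component of a fiber of $\mathcal Z$ above $t=0$. By symmetry, assume that $Z_1\subset Y'$. Then $Z_1$ is a component of $B(Y')$, and $\beta(2L)=\beta$.

Let $R$ be a component of $Z_1\cap Y''$. It has dimension $\beta-1$, and $g$ does not vanish on it. The zero locus of $y''$ in $\mathcal Z$ has a component $Z_2$ of dimension $\beta$ that contains $R$. On $Z_2$ we have $tg=0$, hence $t=0$. So $Z_2$ is a component of the same fiber, and it is bad. Therefore $R\subset B(Y'')$.

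Now fix $Y'$ and let $Y''$ vary. One component $Z_1$ of $B(Y')$ has this property for a very general $Y''$. The part of $\mathcal B$ above $Z_1$ then has dimension at least $\dim|L|+\beta-1$. This is the dimension of the part of $\mathcal I$ above $Z_1$, which is irreducible. Hence $Z_1$ lies in the closed set
$$W=\{x\in X\,;\ (x,Y)\in\mathcal B\ \text{ for all } Y\ni x\},$$
which does not depend on $Y'$. Moreover $W\cap Y'\subset B(Y')$. As $Y'$ is very general, Bertini's theorem gives $Z_1=W_0\cap Y'$ for a component $W_0$ of $W$ of dimension $\beta+1$. Then $W_0\,\eta^{\beta-c+1}H^c=0$, so $\exc(W_0)\geq c+1$. This is a contradiction.
\end{proof}

\section{Extremal rays}\label{sec:rays}

\begin{pro}\label{pro:rays}
If an action of higher rank on $X$ is minimal, then every $K_X$-negative extremal ray has a finite orbit.
\end{pro}

\subsection{A divisible polynomial}
Suppose that such a ray has an infinite orbit. Let $C$ be a curve that generates it, and let $\varphi$ be its contraction \cite[Thm.~3.7]{KM}. Let $E$ be a component of maximal dimension of the locus covered by the contracted curves; possibly $E=X$. Let $e$ be the codimension of $E$, and let $f\geq1$ be the dimension of the general fiber of $\varphi_{|E}$. Since $X$ is smooth, the Ionescu--Wi\'sniewski inequality \cite[Thm.~1.1]{Wi} gives $\dim E+f\geq n$, that is,
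\begin{equation}\label{eq:IW}
e\leq f .
\end{equation}
Classes orthogonal to $C$ are pulled back by $\varphi$, and $\varphi(E)$ has dimension $n-e-f$. So {\sl the polynomial $P_E(x)$ is divisible by $(C\cdot x)^f$}. We shall deduce that $e\geq2f$.

\begin{lem}\label{lem:uz}
There are a non-zero positive form $u$ of dimension $n-e$ and a non-zero $z\in N^*$, non-negative on $\Nef$, such that
\begin{enumerate}
\item $z$ is an eigenvector of $A$ of non-zero weight;
\item $z^f$ divides $P_u$;
\item for every proper closed subset $D\subset X$, the form $u$ is a limit of positive multiples of subvarieties $gE\not\subset D$, with $g\in\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
The orbit of the integral class of $C$ is infinite, so its span $N'\subset N^*$ is unbounded. Write $N'=N^+\oplus N^-$ as in \S\ref{par:groups}. The set $O=\{g\in G\,;\,gC\notin N^-\}$ is Zariski open and non-empty, so finitely many $\Gamma$-translates of $O$ cover $G$.

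Given $D$, put $D_0=\bigcap_{m\geq0}\gamma^{-m}D$. By noetherianity, $\gamma D_0=D_0$. There is $g\in\Gamma\cap O$ with $gE\not\subset D_0$; otherwise the whole orbit of $E$ would lie in finitely many translates of $D_0$, against minimality. Then $\gamma^mgE\not\subset D$ for infinitely many $m$, and $[\gamma^mgC]$ approaches $\P(N^+)$.

Normalize the pairs $(hE,hC)$, $h\in\Gamma$, so that both cycles have degree $1$ with respect to $H$. They stay in a compact set. For each $D$, consider the limits of pairs with $hE\not\subset D$ whose second term lies in $N^+$. We have just seen that they form a non-empty compact set. These sets have the finite intersection property; take $(u,z)$ in all of them. Property (2) passes to the limit.
\end{proof}

\subsection{Generic pairs}
A pair $(\Theta,U)$ of non-zero positive forms, with $\dim U\leq\dim\Theta$, is {\bf generic} if the following holds. For $0\leq j<\dim U$, for $r=\dim\Theta-j$, and for all nef classes $h_1,\dots,h_j,a,b$,
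\begin{equation}\label{eq:generic}
\Theta h_1\cdots h_j(a^r-ra^{r-1}b)>0\ \Longrightarrow\ Uh_1\cdots h_j(a-b)\text{ is positive}.
\end{equation}
The hypothesis is an open condition and the conclusion is a closed one. So Lemmas \ref{lem:siu} and \ref{lem:uz} show that $(X,u)$ is generic. For the same reason, if $T$ kills $\Theta$ and $U$, then \eqref{eq:generic} extends to classes of $\Nef_T$.

\begin{lem}\label{lem:generic}
Let $(\Theta,U)$ be a generic pair killed by $T$, and let $y\in\Nef_T$. Put $p=\nd_\Theta(y)$ and $q=\nd_U(y)$. Then
$$q\leq p,\qquad \dim U-q\leq\dim\Theta-p,$$
and the pair $(\Theta y^p,Uy^q)$ is generic.
\end{lem}

\begin{proof}
For the first inequality, we may assume $p<\dim U$. Apply \eqref{eq:generic} with $j=p$, $h_i=y$, $a=\epsilon H$ and $b=y$. The form $Uy^p(\epsilon H-y)$ is positive for all $\epsilon>0$, so $Uy^{p+1}=0$.

For the second, put $j=\dim\Theta-p$; we may assume $j<\dim U$. Apply \eqref{eq:generic} with $h_i=H$, $a=y$ and $b=\epsilon H$, for a small $\epsilon$. The form $UH^j(y-\epsilon H)$ is positive, so $UH^jy^{\dim U-j}>0$.

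Finally, put $\delta=p-q$, and let $h$ be a product of $j<\dim U-q$ nef classes. Suppose that $\Theta y^ph(a^r-ra^{r-1}b)>0$, where $r=\dim\Theta-p-j$. The expression
$$\Theta y^qh\left((a+sy)^{r+\delta}-(r+\delta)(a+sy)^{r+\delta-1}b\right)$$
is a polynomial in $s$, with leading term
$$\binom{r+\delta}{\delta}s^\delta\;\Theta y^ph(a^r-ra^{r-1}b).$$
It is positive for large $s$. So $Uy^qh(a+sy-b)$ is a positive form, and it equals $Uy^qh(a-b)$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:rays}}
The nef classes given by Lemma \ref{lem:limit} may be orthogonal to $z$. We first dispose of those. Consider the triples $(T,\Theta,U)$ such that
\begin{itemize}
\item[(a)] $T\subset N$ is $G$-invariant, $z(T)=0$, and $\Nef_T/T$ contains no line;
\item[(b)] $\Theta$ is a $T$-section, $T$ kills $U$, and $(\Theta,U)$ is generic;
\item[(c)] $\dim\Theta-\dim U\leq e$, and $z^f$ divides $P_U$.
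\end{itemize}
The triple $(0,X,u)$ is one of them. Choose one with $\dim T$ maximal. Since $z$ has non-zero weight, $N/T$ is unbounded. Let $v\in\Nef_T/T$ be given by Lemma \ref{lem:limit}, and let $V\subset N/T$ be the span of $\Gamma v$.

We claim that $z(V)\neq0$. Otherwise, let $y$ be the sum of a basis of $V$ taken in $\Gamma v$, and form the generic pair $(\Theta',U')=(\Theta y^p,Uy^q)$ of Lemma \ref{lem:generic}. Both forms are killed by $y$, hence by $V$. Let $T'$ be the largest linear subspace in the closure of $\Nef+T+V$. It is $\Gamma$-invariant, hence $G$-invariant, and it is larger than $T$. The forms $z$, $\Theta'$ and $U'$ are non-negative on this closure, so $T'$ kills them. By Lemma \ref{lem:hodge}(2), $\Theta'$ is a $T'$-section. Property (c) persists, because $q\leq p$ and because $P_{U'}$ is a derivative of $P_U$ in a direction on which $z$ vanishes. This contradicts the maximality of $T$.

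Let $k=\nd_\Theta(v)$. By the claim, Corollary \ref{cor:three} and the Zariski density of $\Gamma$, there are $v_1,v_2,v_3\in\Gamma v$ such that
$$z(v_i)\neq0\quad\text{and}\quad\nd_\Theta(\eta)=3k,\quad\text{where }\eta=v_1+v_2+v_3 .$$
Write $P_U=z^f\Psi$. By Lemma \ref{lem:generic}, $P_U$ has degree at most $k$ in the direction $v_i$. So $\Psi$ has degree at most $k-f$ in each direction $v_i$, hence at most $3(k-f)$ in the direction $\eta$. Therefore
$$\nd_U(\eta)\leq f+3(k-f)=3k-2f .$$
The second inequality of Lemma \ref{lem:generic} now gives
$$e\geq\dim\Theta-\dim U\geq\nd_\Theta(\eta)-\nd_U(\eta)\geq2f .$$
Since $f\geq1$, this contradicts \eqref{eq:IW}. \qed

\section{Calabi--Yau and hyperk\"ahler manifolds}\label{sec:CY}

\begin{pro}\label{pro:CY}
Let $X$ be a simply connected projective manifold of dimension $n\geq2$, with Ricci-flat K\"ahler metrics of holonomy $\SU(n)$ or $\Sp(n/2)$. Then no action of higher rank on $X$ is minimal.
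\end{pro}

Suppose that such an action is minimal. Since $\Aut(X)^0$ is trivial, the stabilizer of an ample class is finite \cite{Li}. Hence $G$ is not compact.

Let $\Omega$ be the cotangent bundle. We use the following facts.
\begin{itemize}
\item The restriction of $\Omega$ to a general complete intersection curve of high multiples of ample classes is nef, hence semi-stable. Moreover, $c_2=c_2(X)$ is a positive form \cite{Mi}.
\item The determinant of a torsion free quotient of $\Sym^m\Omega$ is pseudo-effective \cite{CPa}.
\end{itemize}
Let $\pi\colon P\to X$ be the bundle of one-dimensional quotients of $\Omega$, and $\xi$ its tautological class. We omit $\pi^*$ from the notation. Thus $\pi_*\xi^n=0$ and $\pi_*\xi^{n+1}=-c_2$.

\subsection{Three nef classes}
Apply Lemma \ref{lem:limit} to the nef cone, and let $k\geq1$ be the numerical dimension of the resulting eigenvector. By Baire's theorem, there are nef classes $v_1,v_2,v_3$, whose rays lie in $\Lambda$, such that:
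\begin{itemize}
\item[$(*)$] every multihomogeneous polynomial with rational coefficients that vanishes at $(v_1,v_2,v_3)$ vanishes on $\V^3$.
\end{itemize}
Put $\eta=v_1+v_2+v_3$. By Corollary \ref{cor:three}, each $v_i$ has numerical dimension $k$, and $\eta$ has numerical dimension $3k$. Put $c=n-3k$.

If a subvariety $Z$ satisfies $Z\eta^p=0$, then all monomials of degree $p$ in the $v_i$ kill $Z$. By $(*)$, they kill $gZ$ for all $g\in\Gamma$. So the excess with respect to $\eta$ is $\Gamma$-invariant. By Lemma \ref{lem:excess} and minimality, no subvariety has excess greater than $c$. Proposition \ref{pro:transversal} then provides complete intersections $Y$ of dimension $3k$ on which $\eta$ is ample. We call them {\bf transversals}.

\begin{lem}\label{lem:M}
Let $M$ be an integral pseudo-effective class with $Mv_i^kH^{n-k-1}=0$ for one index $i$. Then $MH^{n-1}=0$.
\end{lem}

\begin{proof}
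By $(*)$, the equality holds for the three indices. Since $M$ is a positive form, $Mv_i^k=0$ for all $i$. Hence $M\eta^{3k-1}=0$. Choose a transversal $Y$ on which $M$ remains pseudo-effective. As $\eta_{|Y}$ is ample, $MH^{3k-1}Y=0$.
\end{proof}

\subsection{Symmetric differentials}\label{par:diag}

\begin{lem}\label{lem:diag}
If $a$ is a rational ample class with $a^n>4^n$, then $\xi+a$ is big.
\end{lem}

\begin{proof}
The hypothesis is open in $a$, and $\xi+sH$ is ample for large $s$. So it suffices to show that $\xi+a$ is pseudo-effective. Let $L=ba$ be a very ample multiple such that $\Omega$ is semi-stable on a general intersection $C$ of $n-1$ members of $|L|$. Then $\mathcal E=\Sym^j\Omega$ is semi-stable of degree $0$ on $C$. Cutting down to $C$ one hypersurface at a time, we get
$$h^0(X,\mathcal E\otimes L^l)\leq \mathrm{rk}(\mathcal E)\sum_{p\in\mathbf N^{n-1},\,|p|\leq l}\big((l-|p|)\,b^na^n+1\big)\sim\mathrm{rk}(\mathcal E)\,\frac{(lb)^na^n}{n!}.$$
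Filter the sections of $L^m\boxtimes L^m$ on $X\times X$ by their order of vanishing along the diagonal. The piece of order $j$ embeds in $H^0(X,\Sym^j\Omega\otimes L^{2m})$. So the pieces of order $j<2bm$ have total dimension at most
$$(1+o(1))\,\frac{(2bm)^n}{n!}\cdot\frac{(2mb)^na^n}{n!}.$$
The whole space has dimension $(1+o(1))\big((mb)^na^n/n!\big)^2$, which is larger because $a^n>4^n$. Hence $j\xi+2mba$ is effective for some $j\geq2bm$.
\end{proof}

\subsection{Base loci}\label{par:loci}
Fix $v\in\{v_1,v_2,v_3\}$. For $l\geq1$, let $\mathcal A_l$ be the set of rational ample classes $a$ such that $a^n>4^n$ and $H/l+sv-a$ is ample for some $s>0$. These sets are non-empty and decrease with $l$. Any two classes of $\mathcal A_l$ are dominated by a third one. Since $v^{k+1}=0$, every $a\in\mathcal A_l$ satisfies
\begin{equation}\label{eq:small}
0\leq a\,v^k\,h\leq H\,v^k\,h/l
\end{equation}
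for every product $h$ of $n-k-1$ nef classes.

For a subvariety $Z\subset P$, define, in terms of asymptotic multiplicities,
$$\sigma(Z)=\sup_l\ \inf_{a\in\mathcal A_l}\ \mult_Z\Vert\xi+a\Vert .$$
The asymptotic multiplier ideals $\J(\Vert l(\xi+a)\Vert)$, $a\in\mathcal A_l$, increase with $a$. Let $\J_l$ be the largest one, attained at $a_l$, and let $B_l$ be its zero set. Standard properties of multiplier ideals \cite[Chap.~9 and 11]{La} give the following.
\begin{itemize}
\item[(i)] If $Z\subset B_l$, then $\sigma(Z)>0$. Indeed, a multiplier ideal is trivial where the multiplicity is less than $1$.
\item[(ii)] We have $\ord_Z\J_l\geq l\,\mult_Z\Vert\xi+a_l\Vert-\mathrm{codim}\,Z$. Hence $\liminf\ord_Z\J_l/l\geq\sigma(Z)$.
\item[(iii)] There are $\pi$-ample line bundles $L_l$, of class $l(\xi+a_l+\epsilon_l)$ with $\epsilon_l\to0$ in $N^1(P)$, such that $L_l\otimes\J_l$ is globally generated. This follows from Nadel vanishing and Castelnuovo--Mumford regularity.
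\end{itemize}

\begin{lem}\label{lem:loci}
The sets $\pi(B_l)$ have codimension at least $2$ in $X$.
\end{lem}

\begin{proof}
Otherwise, by (i), there is a subvariety $Z$ with $\sigma(Z)>0$ and $\mathrm{codim}\,\pi(Z)\leq1$. Take one of maximal dimension. Its codimension $q$ satisfies $1\leq q\leq n$. Put $d=n-q$ and $M=\pi_*(Z\xi^d)$. This is an integral divisor class on $X$.

Let $C\subset X$ be a general complete intersection curve of high degree, so that $\xi$ is nef on $\pi^{-1}(C)$. By (i) and the choice of $Z$, the set $B_l\cap\pi^{-1}(C)$ has codimension at least $q$ in $\pi^{-1}(C)$. So $q$ general sections of $L_l\otimes\J_l$ meet properly there. Their intersection contains $Z\cap\pi^{-1}(C)$ with multiplicity at least $(\ord_Z\J_l)^q$. Thus
$$(\ord_Z\J_l)^q\;M\cdot C\leq L_l^q\,\xi^d\cdot C .$$
By continuity, we can replace $C$ by $v^kH^{n-k-1}$. Divide by $l^q$ and let $l\to\infty$. By \eqref{eq:small}, the right-hand side tends to $\xi^nv^kH^{n-k-1}=0$. By (ii),
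$$Mv^kH^{n-k-1}\leq0 .$$
In view of Lemma \ref{lem:M}, it now suffices to show that $M$ is pseudo-effective and that $MH^{n-1}>0$.

If $\pi(Z)$ is a divisor, $M$ is a positive multiple of it, and we are done. Assume that $\pi(Z)=X$. For large $m$, the sheaf $\pi_*\mathcal O_Z(m\xi)$ is a torsion free quotient of $\Sym^m\Omega$. By Riemann--Roch on complete intersection curves, its first Chern class is $m^dM/d!+O(m^{d-1})$. So $M$ is pseudo-effective.

Let $\omega$ be the Ricci-flat metric in the class $H$. Its connection defines a horizontal distribution on $P$. The class $\xi$ is represented by $\theta_V+\theta_H$, where $\theta_V\geq0$ is the Fubini--Study form of the fibers, extended by zero on horizontal vectors, and $\theta_H$ is horizontal. Since $\omega$ is Ricci-flat, $\theta_H\wedge\omega^{n-1}=0$. Hence
$$MH^{n-1}=\int_Z\theta_V^d\wedge\omega^{n-1}\geq0 .$$
The general fiber of $Z\to X$ has dimension $d-1$. So the integral vanishes only if the horizontal distribution is tangent to $Z$. In that case, the iterated brackets of horizontal vector fields are tangent to $Z$ too. As $\omega$ is real analytic, these brackets span the tangent spaces to the orbits of the holonomy group. This group is transitive on the fibers of $\pi$. We would get $Z=P$, which is not the case.
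\end{proof}

\subsection{The second Chern class}
Let $S\subset X$ be a general complete intersection surface. By Lemma \ref{lem:loci}, $B_l\cap\pi^{-1}(S)$ lies in finitely many fibers of $\pi$. By (iii), $L_l$ is nef on $\pi^{-1}(S)$, so $L_l^{n+1}\cdot S\geq0$. Replace $S$ by $v^kH^{n-k-2}$, divide by $l^{n+1}$, and let $l\to\infty$. The terms that contain $a_l$ tend to $0$ by \eqref{eq:small}. We get
$$-c_2\,v^kH^{n-k-2}\geq0 .$$
Since $c_2$ is a positive form, $c_2v_i^k=0$ for $i=1,2,3$. Every monomial of degree $3k-2$ in the $v_i$ is divisible by some $v_i^k$. Therefore
\begin{equation}\label{eq:c2}
c_2\,\eta^{3k-2}=0 .
\end{equation}

Choose a transversal $Y$ contained in none of the sets $\pi(B_l)$ attached to $v_1$, $v_2$ and $v_3$. We claim that $\Omega_{|Y}$ is semi-stable with respect to $\eta$. Let $Q$ be a torsion free quotient, and let $C\subset Y$ be a general complete intersection curve. Write $\epsilon_l=t_l\xi+e_l$, with $e_l\in N$. The line bundle $L_l$ is nef on $\pi^{-1}(C)$, so
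$$(1+t_l)\,c_1(Q)\cdot C\geq-\mathrm{rk}(Q)\,(a_l+e_l)\cdot C .$$
By continuity, $C$ can be replaced by $Y\mu$, for any monomial $\mu$ of degree $3k-1$ in the $v_i$. Choose $v=v_i$ such that $v^k$ divides $\mu$, and let $l\to\infty$. By \eqref{eq:small}, $c_1(Q)\mu\geq0$. So $c_1(Q)\eta^{3k-1}\geq0$, which proves the claim.

On a compact K\"ahler manifold of dimension $r$, with K\"ahler class $\eta$, a semi-stable bundle with $c_1=0$ and $c_2\eta^{r-2}=0$ is a successive extension of unitary flat bundles (\cite[Thm.~2]{Si} for rational classes, \cite{NZ} in general). By \eqref{eq:c2}, this applies to $\Omega_{|Y}$. Hence $c_2H^{3k-2}Y=0$, that is, $c_2H^{n-2}=0$. For a Ricci-flat metric, this number is a positive multiple of the squared $L^2$-norm of the curvature. So $\omega$ is flat. This contradiction proves Proposition \ref{pro:CY}. \qed

\section{Proofs of the main theorems}\label{sec:proofs}

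Let $Z$ be as in Theorem A. Its stabilizer has finite index in $\Gamma$ and acts minimally on $Z$. In particular, the singular locus of $Z$ is empty. By Lemma \ref{lem:inherit}, we may assume that $Z=X$. We pass to finite index subgroups freely.

\subsection{A tower of Fano fibrations}
If $K_X$ is not nef, choose a $K_X$-negative extremal ray. By Proposition \ref{pro:rays}, we may assume that $\Gamma$ fixes it. Its contraction $X\to X_1$ is then equivariant. The contracted curves cover an invariant closed set, so $\dim X_1<\dim X$. The action on $X_1$ is minimal. Hence $X_1$ is smooth, and the contraction has no critical value. The action on $X_1$ has higher rank, so we can repeat the argument. We obtain a smooth equivariant morphism with connected fibers
$$p\colon X\to X_1\to\cdots\to X_r=B,$$
where $K_B$ is nef. The anticanonical bundle is relatively ample at each step. A suitable product of the pull-backs of these bundles is a $p$-ample line bundle $L$, to which the action of $\Gamma$ lifts.

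\subsection{The base}\label{par:base}
By the nonvanishing theorem, $mK_B$ has a non-zero section for some $m>0$. The group $\Aut(B)$ acts on $H^0(B,mK_B)$ through a finite group \cite[Thm.~14.10]{Ue}. So the zero set of this section is invariant under a finite index subgroup, and it must be empty. Thus $c_1(B)=0$.

By the Beauville--Bogomolov theorem \cite{Be}, a finite \'etale cover $\tilde B$ is the product of an abelian variety and of manifolds $Y_i$ as in Proposition \ref{pro:CY}. We choose the cover attached to a characteristic subgroup of $\pi_1(B)$, so that all automorphisms lift. The group of lifts acts minimally on $\tilde B$. The decomposition is unique, so a finite index subgroup preserves the projections to the $Y_i$. Its action on each $Y_i$ is minimal, and it has higher rank by Lemma \ref{lem:inherit}. By Proposition \ref{pro:CY}, there is no factor $Y_i$. Hence $\tilde B$ is an abelian variety.

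\subsection{The fibers}
Replace $L$ by a large power. The frame bundle of $p_*L$ maps to a Hilbert scheme of subvarieties of some $\P^s$. This map is $\Gamma$-invariant and $\GL_{s+1}(\C)$-equivariant. Among the orbits that meet its image, take one of minimal dimension. Its preimage defines a non-empty closed invariant subset of $B$, which must be $B$.

So all polarized fibers of $p$ are isomorphic to one manifold $F\subset\P^s$. The fibration $p$ is associated to a principal bundle under the stabilizer $J$ of $F$ in $\GL_{s+1}(\C)$. A closed $J$-orbit in $F$ defines a closed $\Gamma$-invariant subset of $X$. By minimality, $J$ is transitive on $F$, and $F$ is a flag manifold. This completes the proof of Theorem A. \qed

\subsection{Proof of Theorem B}
By Lemma \ref{lem:T}, Theorem A applies. Let $Z\to B$ be the fibration that it provides, and replace $\Gamma$ by a finite index subgroup that preserves it. Recall that $\GL_d(\C)$ acts faithfully on the flag manifold $\P^d$.

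\smallskip\noindent{\sl The variety $Z$ is a point.} Consider the derivative $\Gamma\to\GL_n(\C)$ at this point. If its image were finite, a finite index subgroup would be tangent to the identity. That subgroup acts non-trivially on $X$. Its first non-trivial jets would then give a non-zero morphism to a complex vector space, against property (T). So the image is infinite. This is the argument of \cite[\S3.1]{CZ1}.

\smallskip\noindent{\sl The base $B$ is a point, but $Z$ is not.} Then $Z$ is a flag manifold on which $\Gamma$ acts minimally, hence with infinite image.

\smallskip\noindent{\sl The base has dimension $d\geq1$.} A finite extension $\tilde\Gamma$ of $\Gamma$ acts minimally on the abelian variety $\tilde B$, by affine maps. This extension has property (T), so it cannot act virtually by translations. Its linear part $\tilde\Gamma\to\GL_d(\C)$ thus has infinite image. By Selberg's lemma, a finite index subgroup of $\tilde\Gamma$ has torsion free image. On this subgroup, the linear part descends to a finite index subgroup of $\Gamma$. \qed

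\section{Complements}\label{sec:compl}

\subsection{A dimension bound for thin groups}
Section \ref{sec:hodge} has a consequence that requires neither minimality nor property (T). Let an action have higher rank, with $G$ non-compact. Let $v$ be a nef eigenvector of $A$ given by Lemma \ref{lem:limit}, with weight $\chi$ and numerical dimension $k$. Lemma \ref{lem:hodge}(3), applied to all Weyl conjugates of $v$, gives
$$\dim X\geq k\cdot\#\{\text{Weyl conjugates of }\chi\}.$$
For instance, if $G$ is locally isomorphic to $\Sp_{2m}(\R)$, $m\geq2$, then $\dim X\geq2m$. If $G$ is split of type $E_6$ or $E_7$, then $\dim X\geq27$ or $\dim X\geq56$.

\subsection{What remains open}
The exclusion of factors of rank one serves only to produce three Weyl conjugates in Corollary \ref{cor:three}. Example \ref{eg:K3} shows that factors $\SO(1,m)$ must be excluded from Theorem A. We do not know whether the other groups of rank one must be. In particular, we have not proved Theorem B for Kazhdan groups with Zariski dense morphisms to $\Sp(1,m)$ or $\F_4^{-20}$.

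We have also not treated non-projective K\"ahler manifolds. Finally, Theorem A describes the minimal invariant subvarieties, not the action on their complement. The Kummer examples of \cite{CZ1} show that birational modifications are needed there.

\end{document}
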